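# The Ahlfors measure conjecture and the Cannon–Thurston theorem fail in hyperbolic 4-space

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge4$ we construct discrete, purely loxodromic closed surface groups in $\mathrm{Isom}^+(\mathbb H^n)$ whose limit sets are nowhere dense, have positive Lebesgue measure, and are not locally connected. Thus the Ahlfors measure conjecture, Sullivan's conservativity theorem, local connectivity of connected limit sets, and the existence of Cannon–Thurston maps all fail in every dimension greater than three.

## 1. Introduction

Let $\Gamma<\mathrm{Isom}(\mathbb H^n)$ be finitely generated and discrete, with limit set $\Lambda(\Gamma)$ and domain of discontinuity $\Omega(\Gamma)$. For $n=3$ the following are central theorems.

* **Ahlfors measure conjecture.** Either $\Lambda(\Gamma)$ is the whole sphere or it has measure zero. Ahlfors [Ah] proved the geometrically finite case. The general case follows from work of Canary [Ca] and the tameness theorem of Agol [Ag] and Calegari–Gabai [CG].
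* **Conservativity** (Sullivan [Su1]). No subset of $\Lambda(\Gamma)$ of positive measure has pairwise disjoint translates.
* **Local connectivity** (Mj [Mj1]). If $\Lambda(\Gamma)$ is connected, then it is locally connected.
* **Cannon–Thurston maps** (Mj [Mj1, Mj2], following [CT]). If $\Gamma$ has no parabolics, its orbit maps extend continuously to the Gromov boundary $\partial\Gamma$.

**Previous results for $n\ge4$.** Ahlfors's theorem on finite-sided polyhedra holds in all dimensions [Ch]. The finiteness theorems of the three-dimensional theory fail in $\mathbb H^4$, by Kapovich–Potyagailo [KP]; see the survey [Ka].

Mj asked whether purely loxodromic surface groups in $\mathbb H^n$ always have Cannon–Thurston maps [Mj3, Question 6.13]. Dular [Du] recently presented a counterexample in an unspecified dimension, adapting the group-theoretic example of Baker–Riley [BR]. A free counterexample also appears in [X]. To my knowledge, the Cannon–Thurston question remained open in $\mathbb H^4$, and no counterexample to the first three statements was known in any real hyperbolic space.

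We show that all four statements fail as soon as $n=4$, for a single group.

**Theorem A.** *Let $n\ge 4$. For every sufficiently large $g$ there is a discrete subgroup $\Gamma<\mathrm{Isom}^+(\mathbb H^n)$, isomorphic to the fundamental group of the closed orientable surface of genus $g$, with the following properties.*

1. *All nontrivial elements are loxodromic, with translation lengths bounded away from zero.*
2. *$\Lambda(\Gamma)$ is nowhere dense in $\partial\mathbb H^n$ and has positive Lebesgue measure.*
3. *Some subset of $\Lambda(\Gamma)$ of positive measure has pairwise disjoint $\Gamma$-translates.*
4. *$\Lambda(\Gamma)$ is connected and is not locally connected.*
5. *There is no continuous equivariant map $\partial\Gamma\to\partial\mathbb H^n$. In particular there is no Cannon–Thurston map.*

*There is also a finitely generated free subgroup $H<\Gamma$ with properties 1, 2, 3 and 5.*

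The dimension is optimal. We do not treat small genus. Unlike [Du], we do not place $\Gamma$ inside a convex cocompact group.

**Outline.** In §2 we construct a finitely generated, purely loxodromic free group $D$ that is *normalized by a parabolic*. All its isometric spheres lie in a solid Euclidean cylinder. Call a Möbius image of this cylinder a *horn*. By ping-pong, a conjugate of $D$ can be freely combined with any discrete group $B$ under which the horn has disjoint translates, even if the tip of the horn is a limit point of $B$.

The translates of the horn then accumulate on round circles, and these circles lie in the limit set of $B*D$. Taking $B$ to be generated by one dilation already destroys the Cannon–Thurston map. For a larger Schottky group $B$, the tip is coded by an infinite word. In §§3–4 we choose this word so that the circles fill a set of positive measure. We form $H=B*D$ in §5 and enlarge it to a surface group in §6.

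Forming a free product with a distorted free group, and then attaching a surface, follows the plan of [BR, Du]. Section 2 uses Bestvina–Brady Morse theory in the manner of [JW, JNW]. Section 6 combines necklaces of spheres, as in [GLT], with Davis's reflection trick [Da].

**Notation.** Put $m=n-1\ge3$ and $\partial\mathbb H^n=\widehat{\mathbb R}^m=\mathbb R^m\cup\{\infty\}$. Let $e$ be the first basis vector and let $\Pi=\{x_m=0\}$. For a unit vector $v$, let $C_r(v)\subset\mathbb R^m$ be the open $r$-neighbourhood of $\mathbb Rv$, and put $C_r=C_r(e)$. For $x\notin\mathbb Re$, the *longitude* $[x]\in\mathbb P(e^\perp)$ is the line spanned by the projection of $x$ to $e^\perp$.

We use the following elementary fact twice.

**(L)** If an isometry maps a half-space into itself, and the bounding hyperplane is at distance at least $c>0$ from its image, then the isometry is loxodromic with translation length at least $c$.

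## 2. A free group in a cylinder

**Proposition 2.1.** *There is a nonelementary, finitely generated, discrete free group $D_0<\mathrm{Isom}^+(\mathbb H^n)$ such that:*

* **(D1)** *Its nontrivial elements are loxodromic, with translation lengths bounded away from zero.*
* **(D2)** *It is normalized by a nontrivial translation $t$ in the direction $e$.*
* **(D3)** *For each $d\ne1$ there is a closed ball $Q_d\subset C_{1/2}$ with $d(\widehat{\mathbb R}^m\setminus C_{1/2})\subset Q_d$. The concentric ball of twice the radius lies in $C_1$. The family $(Q_d)$ is locally finite in $\Omega(D_0)$.*
* **(D4)** *The component of $\Omega(D_0)$ containing $\mathbb R^m\setminus\overline{C_{1/2}}$ is $D_0$-invariant.*

*Proof.* We first take $n=4$.

**Step 1: a reflection group.** Write $\mathbb R^{4,1}=\mathbb R^3\oplus\mathbb R^{1,1}$. Let $n_1,\dots,n_4\in\mathbb R^3$ be the vectors $(\pm1,\pm1,\pm1)$ with an even number of minus signs. Choose a basis $u,u'$ of $\mathbb R^{1,1}$ with $\langle u,u\rangle=\langle u',u'\rangle=-1$ and $\langle u,u'\rangle=-2$. Let $\mathcal R$ consist of the ten vectors
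$$u_i=n_i+u,\qquad u_i'=-n_i+u',\qquad p=2u-u',\qquad p'=2u'-u .$$
For $i\neq j$ we have
$$\langle u_i,u_i\rangle=2,\quad \langle u_i,u_j\rangle=-2,\quad\langle u_i,u_j'\rangle=-1,\quad\langle u_i,u_i'\rangle=-5,$$
$$\langle p,p\rangle=3,\quad\langle p,u_i\rangle=0,\quad\langle p,u_i'\rangle=-3,\quad\langle p,p'\rangle=-6,$$
and the same with primed and unprimed letters exchanged. The timelike vector $o=u+u'$, which we declare future-pointing, has product $-3$ with every $s\in\mathcal R$.

Hence $\mathcal P=\{x\in\mathbb H^4:\langle x,s\rangle\le0\text{ for all }s\in\mathcal R\}$ is a Coxeter polyhedron. Denote each reflection by the same letter as its vector. By [Vi], these reflections generate a discrete Coxeter group $W$ with fundamental domain $\mathcal P$ and defining relations
$$s^2=1,\qquad (u_iu_j')^3=1\ \ (i\ne j),\qquad (pu_i)^2=(p'u_i')^2=1 .$$
Moreover, the stabilizer of a vector $z$ with all $\langle z,s\rangle\le0$ is generated by those $s\in\mathcal R$ orthogonal to $z$.

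Let $\mathcal G$ be the graph on $\mathcal R$ with edges $u_iu_j'$ $(i\neq j)$, $pu_i$ and $p'u_i'$. It is bipartite, so it has no triangles. Consider the closed balls $\{\langle \cdot,s\rangle\ge0\}$ in $\partial\mathbb H^4$. The balls of two nonadjacent vertices are disjoint, except for the pairs $\{u_i,u_j\}$ and $\{u_i',u_j'\}$, which are tangent. In the first case the point of tangency is the null vector $u_i+u_j$. It is orthogonal to $u_i,u_j,p$ and has negative product with the other seven vectors. The second case is symmetric.

**Step 2: parabolics.** *If $g\in W$ is parabolic, then $g^2$ is conjugate to a nonzero power of some $u_iu_j$ or $u_i'u_j'$.*

All the numbers $2\langle s',s\rangle/\langle s,s\rangle$ are integers, so $W$ preserves the lattice $\mathbb Z\mathcal R$. The null line fixed by $g$ is the radical of $\ker(g-1)$. It is therefore spanned by a future-pointing vector $z\in\mathbb Z\mathcal R$. After conjugating $g$, assume that $z$ minimizes the positive integer $-\langle z,o\rangle$ in its $W$-orbit. Then $\langle z,s\rangle\le0$ for all $s\in\mathcal R$, since otherwise reflecting in $s$ would decrease this integer.

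The stabilizer of $z$ is infinite and $\mathcal G$ has no triangles. So $z$ is orthogonal to two nonadjacent vertices, and is a point of tangency. Its stabilizer is $\langle u_i,u_j\rangle\times\langle p\rangle$ or the primed analogue. This proves the claim.

Integrality also bounds the translation lengths of loxodromics in $W$ away from zero. Indeed, those of length at most $1$ have only finitely many characteristic polynomials.

**Step 3: a height function.** The Davis complex $\mathcal X$ of $W$ is contractible [Da]. It is obtained from the Cayley graph by attaching a hexagon to each coset of $\langle u_i,u_j'\rangle$, $i\neq j$, and a square to each coset of $\langle p,u_i\rangle$ or $\langle p',u_i'\rangle$. Its vertex links are copies of $\mathcal G$.

Define involutions $\rho_1,\dots,\rho_4$ of the six 2-element subsets of $\{1,2,3,4\}$ as follows: $\rho_i$ exchanges $\{i,j\}$ and $\{j,k\}$ whenever $(i,j,k,l)$ is an even permutation. Thus $\rho_i$ exchanges the sets containing $i$ with those not containing $i$. For $(i,j,k,l)$ even,
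$$ij\xrightarrow{\rho_i}jk\xrightarrow{\rho_j}ik\xrightarrow{\rho_i}kl,\qquad ij\xrightarrow{\rho_j}il\xrightarrow{\rho_i}jl\xrightarrow{\rho_j}kl.\tag{2.1}$$
In particular $(\rho_i\rho_j)^3=1$.

A *state* is a pair $(I,\pm)$, where $I$ is such a subset. Let $W$ act on states on the right: $u_i$ and $u_i'$ apply $\rho_i$ to $I$, while $p$ and $p'$ change the sign. Fix a state $\sigma_0$ and give the vertex $w$ of $\mathcal X$ the state $\sigma_0w$.

At a vertex of state $(I,\pm)$, declare five edges to point *up*: those labelled $u_i$ or $u_i'$ with $i\in I$, and the one labelled $p$ if the sign is $+$, or $p'$ if the sign is $-$. Every edge points up from exactly one of its ends.

The boundary of every 2-cell consists of two upward paths of equal length, with the same initial and terminal vertices. For a hexagon these are the paths (2.1). For a square, opposite sides are oriented in parallel. Hence there is a function $h\colon W\to\mathbb Z$ with $h(1)=0$ that increases by $1$ along each upward edge.

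The upward edges at a vertex of state $(\{i,j\},+)$ span the path
$$u_j'-u_i-p-u_j-u_i'$$
in $\mathcal G$. The case of sign $-$ is symmetric. The downward edges for a state are the upward edges for the state with complementary subset and opposite sign. So *all ascending and descending links are contractible.*

The words $(u_iu_j)^3$ and $(u_i'u_j')^3$ produce the same sequence of states and height changes as the relator $(u_iu_j')^3$. Therefore
$$h\big(w(u_iu_j)^3\big)=h\big(w(u_i'u_j')^3\big)=h(w)\qquad(w\in W).\tag{2.2}$$

**Step 4: the free group.** We perturb $h$ so that it detects parabolics. Consider the reflection group of the equilateral triangle tiling of $\mathbb R^2$, with a vertex at $0$ and translation lattice $T$. Define a homomorphism $\theta$ from $W$ to this group as follows:

* the $u_i$ go to reflections in four distinct parallel lines of the tiling;
* the $u_i'$ go to reflections in four distinct parallel lines in a second direction;
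* $p$ and $p'$ go to the identity.

Choose a linear form $\ell$ that is integral on $T$ and nonzero on the normals to the lines of the tiling. Put $\psi(w)=\ell(\theta(w)0)\in\mathbb Z$. The change in $\psi$ along an edge of $\mathcal X$ is bounded. So for a large integer $N$, the function $f=Nh+\psi$ increases along every upward edge.

Let $G<W$ be a torsion-free, orientation-preserving subgroup of finite index that acts trivially on states and has $\theta(G)\subset T$. For $g\in G$ and $w\in W$ we have $h(gw)=h(g)+h(w)$, and likewise for $\psi$ and $f$. Set
$$D_0=\ker (f|_G).$$

Each 2-cell is bounded by two $f$-increasing paths, so it can be identified with a convex polygon on which $f$ extends affinely. Do this $G$-equivariantly. The Morse lemma [BB, §2] says that if all ascending and descending links of such a function are contractible, then the inclusion of a level set is a homotopy equivalence. Thus the graph $f^{-1}(1/2)$ is a tree. The group $D_0$ acts on it freely and cocompactly, so $D_0$ is free of finite rank. It is nontrivial because $G$ is not cyclic.

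Let $g\in G$ be parabolic. Step 2 and (2.2) give $h(g^6w)=h(w)$ for some $w$, so $h(g)=0$. By Step 2 again, $\theta(g^2)$ is a nonzero translation normal to a line of the tiling, so $\psi(g)\ne0$. Hence $g\notin D_0$. This proves (D1).

**Step 5: the cylinder.** Use upper half-space coordinates $(x,y)$, $y>0$, with $u_1+u_2$ at $\infty$. Arrange that $u_1,u_2$ are reflections in planes $x_1=\text{const}$ and that $p$ is the reflection in $x_2=0$. Put $W_\infty=\langle u_1,u_2,p\rangle$.

Some nontrivial power $t$ of $u_1u_2$ lies in $G$, which gives (D2). The set $\Lambda(D_0)$ is $t$-invariant and has at least two points. So it is infinite and contains $\infty$.

The other seven walls of $\mathcal P$ are bounded hemispheres. For large $r$, the region $E=\{x_2^2+x_3^2+y^2>r^2\}$ is therefore covered by the $W_\infty$-translates of $\mathcal P$. After rescaling we may take $r=1/5$.

By (D1), $D_0\cap W_\infty=1$, so the sets $dE$, $d\in D_0$, are pairwise disjoint. Let $d\ne1$. Since $E$ contains the horoball $\{y>r\}$, the point $d(\infty)$ is finite. It lies in the closure of $dE$, hence within $r$ of $\mathbb Re$.

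Let $Q_d$ be the closed ball bounded by the isometric sphere of $d^{-1}$. It has centre $d(\infty)$; call its radius $\varrho_d$. The horoball $d\{y>r\}$ has diameter $\varrho_d^2/r$, so $\varrho_d\le r$. As $d$ maps the exterior of $Q_{d^{-1}}$ into $Q_d$, the inclusions in (D3) follow.

These horoballs are disjoint, so a bounded set meets only finitely many $Q_d$ of radius above any given positive number. The centres $d(\infty)$ lie in $\Lambda(D_0)$. This gives local finiteness in $\Omega(D_0)$.

**Step 6: the invariant component.** Seen from $o$, the ten closed balls of Step 1 are convex spherical caps. Their nerve is $\mathcal G$ together with the triangles $pu_iu_j$ and $p'u_i'u_j'$, and it collapses onto $\mathcal G$. By the nerve theorem and Alexander duality, the complement $V$ of their union in $S^3$ is connected.

Each of the ten spheres has points lying in no other ball. Indeed, the other balls meet it in proper closed caps or points, which are disjoint away from a finite set, and such sets cannot cover a 2-sphere. Near such a point, the sphere of $s$ lies in $\Omega(W)$ and joins $V$ to $sV$. So the component of $\Omega(W)$ containing $V$ is $W$-invariant. Since $V$ contains points outside $\overline{C_{1/2}}$, this gives (D4).

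For $n>4$, take the Poincaré extension of $D_0$. The isometric spheres keep their centres and radii, so (D1)–(D3) persist. The component in (D4) contains the invariant connected set just found, so it is invariant. ∎

## 3. A walk on the sphere

Let $\mu$ be the rotation-invariant probability measure on the unit sphere $S^{m-1}\subset\mathbb R^m$.

**Proposition 3.1.** *There are rotations $R_1,\dots,R_q\in SO(m)$, indices $j_1,j_2,\ldots\in\{1,\dots,q\}$, and unit vectors $v_0,v_1,\dots$ with $v_k=R_{j_k}v_{k-1}$, such that:*

1. *$\operatorname{dist}(v_k,\Pi)\ge\beta$ for some $\beta>0$ and all $k$;*
2. *the longitudes $[v_k]$ have pairwise disjoint open neighbourhoods $I_k\subset\mathbb P(e^\perp)$;*
3. *the set $K$ of accumulation points of $(v_k)$ has $\mu(K)\ge2/5$.*

*Proof.* We use the spectral gap theorem of Margulis, Sullivan and Drinfeld [Ma, Su2, Dr]; see also [Lu]. It states that for $m\geq3$ there is a finite list of rotations whose averaging operator
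$$\mathsf Tf(v)=\frac1q\sum_{j=1}^q f(R_jv)$$
has norm less than $1$ on the functions of mean zero in $L^2(S^{m-1})$. Passing to a power of $\mathsf T$, assume that this norm is at most $1/10$.

**General position.** Replacing every $R_j$ by $RR_j$, for a single $R\in SO(m)$, does not change the norm. For a nonempty positive word $w$, the map $R\mapsto w(RR_1,\dots,RR_q)$ is homotopic to a positive power map of $SO(m)$. It has nonzero degree, so it is onto. Hence the real-analytic function
$$(R,v)\longmapsto e\wedge v\wedge w(RR_1,\dots,RR_q)v$$
is not identically zero, and its zero set is null. By Fubini's theorem we may choose $R$, and rename the rotations, so that for almost every $v_0$ the following holds: along every walk $v_k=R_{j_k}v_{k-1}$ starting at $v_0$, the longitudes are defined and pairwise distinct.

**Stable sets.** Call a nonempty Borel set $Z$ *stable* if $\mathsf T1_Z\ge1/2$ at every point of $Z$.

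(a) *Every open $\rho$-neighbourhood $Z'$ of a stable set $Z$ is stable, and $\mu(\overline Z)\ge2/5$.*

The first claim holds because the $R_j$ are isometries. Then
$$\tfrac12\mu(Z')\le\langle \mathsf T1_{Z'},1_{Z'}\rangle\le\mu(Z')^2+\tfrac1{10}\mu(Z'),$$
so $\mu(Z')\ge2/5$. Let $\rho\to0$.

(b) *If $A_0$ is Borel and $\mu(A_0)\le1/20$, then the complement of $A_0$ contains a stable set of measure at least $9/10$.*

Define an increasing sequence by $A_{i+1}=A_0\cup\{\mathsf T1_{A_i}>1/2\}$. If $\mu(A_i)\le1/10$, Chebyshev's inequality gives
$$\mu(A_{i+1})\le\frac1{20}+\frac{10^{-3}}{(2/5)^2}<\frac1{10}.$$
The complement of $\bigcup A_i$ is the required set.

(c) *If $Z$ is stable, $v\in Z$, and $V$ is open with $\mu(V)>3/5$, then some walk of positive length starts at $v$, stays in $Z$, and ends in $V$.*

Indeed, the endpoints of all walks of positive length from $v$ inside $Z$ form a stable set. Apply (a) to it.

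**The construction.** Enumerate as $V_0,V_1,\dots$ the finite unions of members of a countable base of $S^{m-1}$ that have measure greater than $3/5$. Put $M_{-1}=\Pi\cap S^{m-1}$. Once $v_l$ is defined, let $M_l$ be the great circle through $e$ and $v_l$. For $l\ge-1$, choose $\epsilon_l>0$ so that the $\epsilon_l$-neighbourhood of $M_l$ has measure at most $2^{-l}/80$. These bounds sum to $1/20$.

Once $M_l$ is known for all $l<i$, statements (b) and (a) give an open stable set $Z_i$ with
$$\mu(Z_i)\ge9/10,\qquad \operatorname{dist}(Z_i,M_l)\ge\epsilon_l/2\quad(-1\le l<i).$$

Choose $v_0\in Z_0$ in general position as above. At the start of stage $i\geq0$ the walk has at least $i$ steps and ends in $Z_i$. Thus $Z_{i+1}$ can be defined. Using (c) twice, extend the walk inside $Z_i$ so that it visits $V_i$ and then ends in $Z_{i+1}$.

Assertion 1 is clear. For each $l$, all but finitely many $v_k$ are at distance at least $\epsilon_l/2$ from $M_l$, and none with $k\ne l$ lies on $M_l$. So $[v_l]$ is at positive distance from the set of all the other longitudes. This gives assertion 2.

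Finally, the closure of $\{v_k\}$ meets every $V_i$, so its open complement has measure at most $3/5$. This closure differs from $K$ by a countable set. ∎

Repeating a rotation in the list does not affect the conclusions. We may therefore assume that $q+1+\operatorname{rank}D_0$ is even.

## 4. A horn with disjoint translates

### 4.1. The Schottky group

Let $J(x)=x/|x|^2$. For $\zeta\in\mathbb R^m\setminus\{0\}$ put $\Phi_\zeta(x)=J(Jx+J\zeta)$. This Möbius map satisfies
$$\Phi_\zeta(0)=0,\qquad\Phi_\zeta'(0)=\mathrm{Id},\qquad\Phi_\zeta(\infty)=\zeta,\qquad|\Phi_\zeta'(x)|=\frac{|\zeta|^2}{|x+\zeta|^2}.\tag{4.1}$$
Put $a_j=j+2$ for $0\le j\le q$, and $\lambda=q+3$. For a large number $\tau$, define
$$b(x)=\lambda x,\qquad c_j(x)=\Phi_{a_je}\big(\tau^2R_j^{-1}(x+a_je)\big)\quad(1\le j\le q),$$
$$\Delta_j^-=\{|x+a_je|\le1/\tau\}\quad(0\le j\le q),\qquad\Delta_j^+=J\{|x-e/a_j|\le1/\tau\}\quad(1\le j\le q).$$
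The map $c_j$ sends the exterior of $\Delta_j^-$ onto the interior of $\Delta_j^+$, and
$$c_j(\infty)=a_je,\qquad c_j^{-1}(0)=-a_je,\qquad (c_j^{-1})'(0)=\tau^{-2}R_j.\tag{4.2}$$
The ball $\Delta_0^-$ is not paired with any other ball. It marks where the horn will start. Call all the balls $b^i\Delta_j^\pm$, $i\in\mathbb Z$, *holes*, including those with $j=0$.

Define the *slope* of $x\ne0$ by $\operatorname{sl}(x)=|x_m|/|x|$. For a unit vector $v$ of slope at least $\beta$, consider the curves
$$\ell_j^-(v)=\{-a_je+sv:s\in\mathbb R\},\qquad \ell_j^+(v)=\{J(e/a_j+sv):s\in\mathbb R\}.$$
On either curve, the point with parameter $s$ has slope at least $\beta|s|/(\lambda+|s|)$. It lies in $\operatorname{int}\Delta_j^\pm$ exactly when $|s|<1/\tau$.

As $\tau\to\infty$, the ball $\Delta_j^\pm$ shrinks to $\pm a_je$, and the maximal slope on the holes tends to $0$. So a point of $\ell_j^\pm(v)$ that lies in a hole must be close to $\pm a_je$, uniformly in $v$. We can therefore fix $\tau$, and then $\kappa\in(0,\beta)$, so that for all such $v$:

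* **(S1)** The balls $\Delta_j^\pm$ are disjoint and lie in $\{1<|x|<\lambda\}$. All points of holes have slope less than $\beta/2$.
* **(S2)** The curve $\ell_j^\pm(v)$ meets no hole except $\Delta_j^\pm$. Its points outside $\operatorname{int}\Delta_j^\pm$ have slope greater than $\kappa$.

Now $B=\langle b,c_1,\dots,c_q\rangle$ is a classical Schottky group of rank $q+1$. A fundamental domain for its action on $\Omega(B)$ is
$$F=\{1\le|x|\le\lambda\}\setminus\bigcup_{j\ge1}\operatorname{int}\Delta_j^\pm .$$
Put $\mathcal C=\bigcup_i b^iF$. If $g\in B$ and $g\mathcal C$ meets $\operatorname{int}\mathcal C$, then $g\in\langle b\rangle$.

Set $j_0=0$ and define the *sectors*
$$\mathcal S_k=\{x\in\mathbb R^m\setminus\{0\}:\operatorname{sl}(x)>\kappa,\ [x]\in I_k\}.$$
They are open, pairwise disjoint, and invariant under multiplication by nonzero scalars.

### 4.2. One passage through $\mathcal C$

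Let $g$ be a Möbius map for which $\eta=g(0)$ and $\xi=g(\infty)$ are finite. Write $g'(0)=rA$, with $r>0$ and $A$ orthogonal. Then
$$g(x)=\eta+\Phi_{\xi-\eta}(rAx).\tag{4.3}$$

**Lemma 4.1.** *For each $k\ge0$ there is $\delta_k>0$ with the following property. Suppose that $N\in\mathbb N$ and that each of the numbers*
$$\lambda^{-N},\qquad|\eta+a_{j_k}e|,\qquad|\lambda^{-N}\xi-a_{j_{k+1}}e|,\qquad r,\qquad|Ae-v_k|\tag{4.4}$$
*is less than $\delta_k$. Then the horn $U=g(C_1)$ satisfies:*

1. *$b^iU\cap U=\emptyset$ for all $i\ne0$;*
2. *$U$ meets no holes except $\Delta^-_{j_k}$ and $b^N\Delta^+_{j_{k+1}}$, and it lies in the union of $\mathcal S_k$ with the interiors of these two holes.*

*Proof.* Take any sequence of pairs $(g,N)$ along which the numbers (4.4) tend to $0$. It suffices to show that both conclusions hold eventually. Write $a=a_{j_k}$, $a'=a_{j_{k+1}}$, $v=Ae$ and $\zeta=\xi-\eta$. Then $\lambda^{-N}\zeta\to a'e$.

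The sine of the angle between $e$ and $v_k$ is at least $\beta$. So eventually $|x+\zeta|\ge\beta|\zeta|/2$ on $C_r(v)$. By (4.1), $U$ then lies within distance $4r/\beta^2\to0$ of its core circle
$$L=\{\eta+J(sv+J\zeta):s\in\mathbb R\cup\{\infty\}\}.$$

*Conclusion 1.* Let $\mathcal B$ be the Euclidean ball whose boundary has $L$ as a great circle. Its radius tends to infinity. Its inward unit normal at $\eta$ converges to the unit vector $\nu$ along the component of $e$ orthogonal to $v_k$. So $\mathcal B$ converges to the half-space $\{\langle x+ae,\nu\rangle\ge0\}$, which contains $0$ in its interior.

Thus $\mathcal B$ eventually contains a fixed ball about $0$. Its Minkowski functional is then positively homogeneous, uniformly Lipschitz, and equal to $1$ on $L$. Eventually its values on $U$ lie in $(2/3,4/3)$. Since $\lambda>2$, conclusion 1 follows.

*Conclusion 2.* Choose a point $x=\eta+J(sv+J\zeta)+o(1)$ in each $U$. After passing to a subsequence, one of three cases occurs.

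* $s\to s_0\ne0$, possibly $s_0=\infty$. Then $x\to-ae+v_k/s_0\in\ell^-_{j_k}(v_k)$.
* $\lambda^Ns\to s_1\in\mathbb R$. Then $\lambda^{-N}x\to J(s_1v_k+e/a')\in\ell^+_{j_{k+1}}(v_k)$.
* $s\to0$ and $\lambda^N|s|\to\infty$. Then $sx\to v_k$.

Off the axis $\mathbb Re$, both limiting curves have longitude $[v_k]$. The holes are closed and locally finite in $\mathbb R^m\setminus\{0\}$. So in the first two cases, (S2) shows that $x$ eventually lies in the stated union and in no other hole. In the third case the same follows from (S1). ∎

### 4.3. Infinitely many passages

**Proposition 4.2.** *There are a Möbius map $g_0$, with $g_0(0)=-a_0e$ and $\xi:=g_0(\infty)\in\Lambda(B)$, and distinct elements $\gamma_k\in B$, such that $U=g_0(C_1)$ has the following properties.*

* **(H1)** *The translates $gU$, $g\in B$, are pairwise disjoint.*
* **(H2)** *If $x\in F\cap gU$ with $g\in B$ and $\operatorname{sl}(x)<\kappa$, then $g=1$ and $x\in\Delta_0^-$.*
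* **(H3)** *For each $v\in K$ there are $a>0$ and a subsequence along which*
$$\gamma_k^{-1}g_0(x)=\phi_k(r_kA_kx),$$
*where $r_k\to0$, the $A_k$ are orthogonal with $A_ke\to v$, and the Möbius maps $\phi_k$ converge to the translation by $-ae$.*

*Proof.* We may assume that $\delta_k<1$ and that $\delta_k$ decreases to $0$. We choose positive integers $N_k$ inductively and put
$$\gamma_0=1,\qquad\gamma_{k+1}=\gamma_kb^{N_k}c_{j_{k+1}},\qquad\eta_k=\gamma_k^{-1}(-a_0e).$$

**Choice of the exponents.** Suppose $N_0,\dots,N_{k-1}$ are chosen. Write the derivative of $c_{j_{k+1}}^{-1}b^{-N_k}$ at $\eta_k$ as $s_{k+1}\widetilde R_{k+1}$, with $s_{k+1}>0$ and $\widetilde R_{k+1}\in SO(m)$. By (4.2), every sufficiently large $N_k$ satisfies
$$\lambda^{-N_k}<\delta_k,\qquad|\eta_{k+1}+a_{j_{k+1}}e|<\delta_{k+1},\qquad s_{k+1}<\delta_{k+1},\qquad\|\widetilde R_{k+1}-R_{j_{k+1}}\|<2^{-k-1}\delta_k,$$
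and, if $k\ge1$,
$$|c_{j_k}(x)-a_{j_k}e|<\delta_{k-1}\quad\text{whenever }|x|\ge\lambda^{N_k}.\tag{4.5}$$
Fix such an $N_k$.

**Choice of the tip.** The nested Schottky balls $\gamma_kb^{N_k}\Delta^+_{j_{k+1}}$ shrink to a point $\xi\in\Lambda(B)$. Put $\xi_k=\gamma_k^{-1}\xi$. Then $|\xi_k|\ge\lambda^{N_k}$ and $\lambda^{-N_k}\xi_k=c_{j_{k+1}}(\xi_{k+1})$. By (4.5),
$$|\lambda^{-N_k}\xi_k-a_{j_{k+1}}e|<\delta_k .$$

**Choice of the direction.** Put $P_k=\widetilde R_k\cdots\widetilde R_1$ and $P_0=\mathrm{Id}$. We have
$$|P_{k+1}^{-1}v_{k+1}-P_k^{-1}v_k|=|(R_{j_{k+1}}-\widetilde R_{k+1})v_k|<2^{-k-1}\delta_k .$$
So $P_k^{-1}v_k$ converges to a unit vector $v_*$, and $|P_kv_*-v_k|<\delta_k$ for every $k$.

Define $g_0$ by (4.3), using $\eta_0$, $\xi$, $r_0=\delta_0/2$, and a rotation $A_0$ with $A_0e=v_*$. By the chain rule, the data of $\gamma_k^{-1}g_0$ are
$$\eta_k,\qquad\xi_k,\qquad r_k=s_k\cdots s_1r_0<\delta_k,\qquad A_k=P_kA_0 .$$
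Thus Lemma 4.1 applies to every $U_k=\gamma_k^{-1}U$, with $N=N_k$.

For (H3), choose a subsequence with $v_k\to v$ and $j_k$ constant. Then use (4.3) and the fact that $\Phi_\zeta\to\mathrm{id}$ as $\zeta\to\infty$.

**Disjointness.** We first show that
$$U\subset\bigcup_k\gamma_k\mathcal C.\tag{4.6}$$
Suppose that $x\in U$ and that $x_k=\gamma_k^{-1}x\notin\mathcal C$ for all $k$. By Lemma 4.1(2), $x_k$ lies in the interior of $\Delta^-_{j_k}$ or of $b^{N_k}\Delta^+_{j_{k+1}}$. For $k=0$ the second alternative holds, because $\Delta_0^-\subset\mathcal C$. If it holds for $k$, then $x_{k+1}\notin\Delta^-_{j_{k+1}}$, so it holds for $k+1$. Hence $x=\xi$. But $\xi=g_0(\infty)\notin U$. This proves (4.6).

Now let $x\in gU\cap\operatorname{int}\mathcal C$, with $g\in B$. By (4.6), $g=b^i\gamma_k^{-1}$ for some $i$ and $k$, and then $b^{-i}x\in U_k$. Lemma 4.1(2) gives
$$x\in\mathcal S_k,\qquad\text{or else}\qquad k=0\ \text{ and }\ x\in b^i\Delta_0^-.\tag{4.7}$$

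The point $x$ determines $k$. If $x$ lies in a $\langle b\rangle$-translate of $\Delta_0^-$, then $k=0$, since no other $U_k$ meets these holes. Otherwise $x\in\mathcal S_k$, and the sectors are disjoint. By Lemma 4.1(1), $x$ then determines $i$, and hence $g$.

Since $U$ is open and $B\cdot\operatorname{int}\mathcal C$ is dense in the sphere, (H1) follows. Property (H2) follows from (4.7) for $x\in\operatorname{int}F$, and for $x\in\partial F$ by openness of $gU$. ∎

## 5. The free group

Put
$$D=g_0D_0g_0^{-1},\qquad H=\langle B,D\rangle,\qquad U'=g_0(C_{1/2}),\qquad \mathcal A=U\setminus\overline{U'}.$$
The collar $\mathcal A$ is open, and it is connected because $m\ge3$. Note that $\overline{U'}\subset U\cup\{\xi\}$.

**Lemma 5.1.** *The group $H$ is discrete and equals $B*D$, so it is free of finite even rank. The $H$-translates of $\mathcal A$ are pairwise disjoint. Property 1 of Theorem A holds for $H$.*

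*Proof.* Nontrivial elements of $B$ map $U$ into its complement. Nontrivial elements of $D$ map the complement of $U'$ into $U'$. So a nonempty reduced word in $B*D$ maps $\mathcal A$ into $U'$ if its leftmost letter is in $D$, and into the complement of $U$ otherwise. This proves the first two assertions.

Property 1 holds for $B$ and for $D$. An element conjugate into neither factor is conjugate to a reduced word $d_1b_1\cdots d_lb_l$. In the coordinates of Proposition 2.1, this word maps $C_1$ into $Q_{d_1}$. In particular it maps the concentric double of $Q_{d_1}$ into $Q_{d_1}$. By (L), it is loxodromic with translation length at least $\log2$. ∎

In particular $\mathcal A\subset\Omega(H)$, so $\Lambda(H)$ is nowhere dense.

**Lemma 5.2.** *Let $v\in K$, and take $a$ and a subsequence as in (H3). Every point of the line $-ae+\mathbb Rv$ is the limit, along this subsequence, of points $z_k\in\gamma_k^{-1}(\Lambda(D)\cap U')$.*

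*Proof.* Let $z$ be a fixed point of a nontrivial element of $D_0$. By (D2) and (D3), all the points $t^iz$ lie in $\Lambda(D_0)\cap C_{1/2}$. Since $r_k\to0$, for any $s\in\mathbb R$ there are integers $i_k$ with $r_k\,t^{i_k}(z)\to se$. Then $\gamma_k^{-1}g_0(t^{i_k}z)\to-ae+sv$. ∎

**Proposition 5.3.** *The set $X=\{sv:v\in K,\ 1<s<\lambda\}$ has positive Lebesgue measure, lies in $\Lambda(H)$, and has pairwise disjoint $H$-translates. There is no continuous equivariant map $\partial H\to\widehat{\mathbb R}^m$.*

*Proof.* The measure of $X$ is positive because $\mu(K)>0$.

By Lemma 5.2, each point of $-ae+\mathbb Rv$ lies in $\Lambda(H)$. It is also a limit of points from distinct $B$-translates of $U$. These translates are open and disjoint, so the point is not in their union $BU$. The set $\Lambda(H)\setminus BU$ is closed and $b$-invariant. Applying $b^{-i}$ and letting $i\to\infty$ shows that it contains $\mathbb Rv$. Hence $X\subset\Lambda(H)\setminus BU$.

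By (S1), $X\subset\operatorname{int}F$, so nontrivial elements of $B$ move $X$ off itself. By the ping-pong in Lemma 5.1, every element of $H\setminus B$ maps the complement of $BU$ into $BU$. So these elements also move $X$ off itself.

Suppose $f\colon\partial H\to\widehat{\mathbb R}^m$ is continuous and equivariant. The closed $D$-invariant set $f(\partial D)$ contains $\Lambda(D)$. The infinite words in $\gamma_k^{-1}\partial D$ all begin with $\gamma_k^{-1}$, so the diameters of these sets in $\partial H$ tend to $0$. By uniform continuity, the spherical diameters of $\gamma_k^{-1}\Lambda(D)$ tend to $0$. This contradicts Lemma 5.2. ∎

We have proved properties 1, 2, 3 and 5 for $H$. To attach a surface we need one more property.

**Lemma 5.4.** *The component $\Omega_0$ of $\Omega(H)$ containing $\mathcal A$ is $H$-invariant.*

*Proof.* Let $E=\widehat{\mathbb R}^m\setminus U$. The $H$-orbit of a point $x\in \mathcal A$ lies in $Bx\cup BU'$, and also in $Dx\cup DE$. Its set of accumulation points is $\Lambda(H)$. Using the local finiteness in (D3), we obtain
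$$\Lambda(H)\subset\overline{BU'},\qquad\Lambda(H)\subset\Lambda(D)\cup DE.\tag{5.1}$$

*Invariance under $D$.* Let $\Omega_D$ be the invariant component of $\Omega(D)$ given by (D4). It contains $E'=\widehat{\mathbb R}^m\setminus\overline{U'}$. The set $\Omega_D\setminus DE$ is open and $D$-invariant. It contains $\mathcal A$, and it lies in $\Omega(H)$ by (5.1). It suffices to show that it is connected.

The open sets $dE'$ are pairwise disjoint and cover $\Omega_D\cap DE$. Each meets $\Omega_D\setminus DE$ in the connected set $d\mathcal A$. Given a separation of $\Omega_D\setminus DE$ into two open sets, add each $dE'$ to the one containing $d\mathcal A$. This separates $\Omega_D$, which is impossible.

*Invariance under $B$.* Put
$$Y^+=\{x\in F\setminus\Delta_0^-:\operatorname{sl}(x)<\kappa\},\qquad Y=(\Pi\cap\operatorname{int}F)\setminus\Delta_0^- .$$
By (H2), $BY^+$ is disjoint from $BU$. By (5.1), its interior lies in $\Omega(H)$. This interior contains $Y$, which is connected since $\dim\Pi\ge2$.

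For $j\ge1$, choose a unit vector $u\in\Pi\cap R_j\Pi$; this is possible since $m\ge3$. The point $y=-a_je+u/\tau\in\partial\Delta_j^-$ satisfies $y\in\Pi$ and $c_jy\in\Pi$. A small ball about $y$ therefore lies in $Y^+\cup c_j^{-1}Y^+$ and meets both $Y$ and $c_j^{-1}Y$. Similarly, a small ball about a unit vector of $\Pi$ joins $Y$ to $b^{-1}Y$. So the component of $\Omega(H)$ containing $Y$ is $B$-invariant.

It remains to join $Y$ to $\mathcal A$. Follow the axis $\mathbb Re$ from a point of $Y$ just outside $\Delta_0^-$ to the centre $-a_0e\in U'$. By (H2), a neighbourhood of this segment meets no $B$-translate of $U$ other than $U$. By (5.1), the segment stays in $\Omega(H)$ until it first meets $\overline{U'}$. The meeting point is not $\xi$, so it lies in $U$. The points just before it lie in $\mathcal A$. ∎

## 6. The surface group

Since $H$ has even rank, we can identify it with $\pi_1(\Sigma)$, where $\Sigma$ is a compact orientable surface with one boundary component. Let $w\in H$ represent the boundary.

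### 6.1. A necklace

**Lemma 6.1.** *For every sufficiently large integer $L$ there are closed round balls $O_i\subset\Omega_0$, $i\in\mathbb Z$, with $O_{i+L}=wO_i$ and the following properties. The balls $hO_i$, for $h\in H$ and $0\le i<L$, are distinct and do not cover $\Omega_0$. Two of them meet orthogonally if they have the form $hO_i,hO_{i+1}$, and are disjoint otherwise.*

*Proof.* By Lemma 5.4 there is a path in $\Omega_0$ from a point to its image under $w$. It projects to a loop in the manifold $\Omega_0/H$. This manifold has dimension at least $3$, so the loop is homotopic to a smoothly embedded circle. Lift the circle to $\sigma\colon\mathbb R\to\Omega_0$ with $\sigma(s+1)=w\sigma(s)$.

Represent $\sigma(s)$ by the unique future-pointing null vector $\mathbf x(s)\in\mathbb R^{n,1}$ for which $\langle \mathbf x',\mathbf x'\rangle\equiv1$. Put $\mathbf y=\mathbf x''+\frac12\langle \mathbf x'',\mathbf x''\rangle \mathbf x$. Then $\mathbf y$ is null and $\langle \mathbf x,\mathbf y\rangle=-1$. So
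$$\mathbf e_\epsilon(s)=\mathbf x(s)/\epsilon-\epsilon\,\mathbf y(s)/2$$
is a unit spacelike vector, and $\mathbf e_\epsilon(s+1)=w\,\mathbf e_\epsilon(s)$. The ball $O_\epsilon(s)=\{\langle\cdot,\mathbf e_\epsilon(s)\rangle\ge0\}$ shrinks to $\sigma(s)$ as $\epsilon\to0$.

Taylor expansion gives, uniformly in $s$ and in $\epsilon\le1$,
$$\langle \mathbf e_\epsilon(s),\mathbf e_\epsilon(s+u)\rangle=1-\frac{u^2}{2\epsilon^2}\big(1+O(u)\big)+O(u).\tag{6.1}$$
With $u=\epsilon z$, the left side extends smoothly to $\epsilon=0$, where it equals $1-z^2/2$. By the implicit function theorem, for small $\epsilon$ it vanishes at a point $z=z(\epsilon,s)$. Here $z(\epsilon,s)$ is continuous, $1$-periodic in $s$, and satisfies $z(0,s)=\sqrt2$.

Put $s_0=0$ and $s_{i+1}=s_i+\epsilon z(\epsilon,s_i)$. For large $L$ we have $s_L<1$ when $\epsilon=1/(2L)$, and $s_L>1$ when $\epsilon=1/L$. Choose $\epsilon$ in between with $s_L=1$. Extend the sequence by $s_{i+L}=s_i+1$, and let $O_i=O_\epsilon(s_i)$.

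Consecutive balls are orthogonal. Nonconsecutive parameters differ by at least $5\epsilon/2$. There is $u_0>0$, independent of $\epsilon$, such that (6.1) is less than $-1$ for $5\epsilon/2\le u\le u_0$. The corresponding balls are therefore disjoint. All remaining pairs are disjoint for small $\epsilon$, because the circle is embedded in $\Omega_0/H$ and $H$ acts freely and properly on $\Omega_0$. Finally, the balls project into a small neighbourhood of the circle, so they do not cover $\Omega_0$. ∎

Take $L$ even. Let $\mathcal O$ be the union of all the balls $hO_i$. They form a locally finite family in $\Omega(H)$, and their spherical diameters tend to $0$. Removing the open half-spaces over them from $\mathbb H^n$ leaves an $H$-invariant right-angled polyhedron $P$.

By Poincaré's theorem, the reflections in the faces of $P$ generate a discrete right-angled Coxeter group $R$ with fundamental domain $P$. Since $H$ is discrete and preserves $P$, the group
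$$\widehat\Gamma=\langle R,H\rangle=R\rtimes H$$
is discrete.

A nontrivial element of $R$ maps $P$ into one of the removed half-spaces, together with its bounding hyperplane. Hence
$$\rho(\widehat{\mathbb R}^m\setminus\mathcal O)\subset\mathcal O\qquad(\rho\in R\setminus\{1\}).\tag{6.2}$$
Thus the nonempty, open, $H$-invariant set $\Omega(H)\setminus\mathcal O$ is moved off itself by every element of $\widehat\Gamma\setminus H$. It follows that
$$\Lambda(H)\subset\Lambda(\widehat\Gamma)\subset\Lambda(H)\cup\mathcal O\ne\widehat{\mathbb R}^m.\tag{6.3}$$

Give $\Sigma$ a hyperbolic metric in which its boundary is a right-angled geodesic $L$-gon. Its universal cover is a convex right-angled polygon $P_2\subset\mathbb H^2$. The sides of $P_2$ correspond $H$-equivariantly to the balls $hO_i$, and adjacent sides correspond to orthogonal balls. So the same abstract group $R\rtimes H$ acts faithfully, properly and cocompactly on $\mathbb H^2$.

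Map $\widehat\Gamma$ onto $(\mathbb Z/2)^2$ by killing $H$ and sending the reflection in $hO_i$ to the first or second generator according to the parity of $i$. Let $\Gamma$ be the kernel. Point stabilizers in $\mathbb H^2$ inject into $(\mathbb Z/2)^2$, so $\Gamma$ acts freely on $\mathbb H^2$. It preserves orientation on both $\mathbb H^2$ and $\mathbb H^n$, and it contains $H$.

Thus $\Gamma$ is a closed orientable surface group of Euler characteristic $4\chi(\Sigma)-L$. As $L$ ranges over the large even integers, every sufficiently large genus occurs. Also $\Lambda(\Gamma)=\Lambda(\widehat\Gamma)$.

### 6.2. Proof of Theorem A

**Property 1.** Call the fixed hyperplanes of reflections in $R$ *walls*, in both $\mathbb H^2$ and $\mathbb H^n$. In either space, two distinct walls cross exactly when their reflections commute. A half-space bounded by a wall is a union of chambers, indexed by a subset of $R$ that depends only on the Coxeter system. So crossing of walls and nesting of half-spaces agree in the two spaces, $\widehat\Gamma$-equivariantly.

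The necklace balls form finitely many $H$-orbits and are locally finite in $\Omega(H)$. So there is $c>0$ such that hyperplanes over disjoint necklace balls are at distance at least $c$. An open ball of radius $c/2$ centred in $P$ then meets at most two of the hyperplanes bounding $P$, and if it meets two they are orthogonal. It is covered by the images of $P$ under the finite group generated by the corresponding reflections, and meets no other wall. Hence any two disjoint walls in $\mathbb H^n$ are at distance at least $c$.

Let $\gamma\in\Gamma\setminus\{1\}$. If its axis in $\mathbb H^2$ meets no wall, then $\gamma$ preserves a translate of $P_2$. It is then conjugate into $H$, and Lemma 5.1 applies.

Otherwise the axis crosses some wall $\mathcal W$ transversally. No three walls in $\mathbb H^2$ cross pairwise, so two of $\mathcal W,\gamma\mathcal W,\gamma^2\mathcal W$ are disjoint. Thus $\gamma$ or $\gamma^2$ maps a half-plane bounded by $\mathcal W$ strictly into itself. The same holds for the corresponding half-space in $\mathbb H^n$. By (L), $\gamma$ is loxodromic with translation length at least $c/2$.

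**Properties 2 and 3.** By (6.3), the limit set $\Lambda(\Gamma)$ is a proper subset of the sphere, hence nowhere dense. It contains the set $X$ of Proposition 5.3, which has positive measure.

Nontrivial elements of $H$ move $X$ off itself. Suppose $\gamma=\rho h$ with $\rho\in R\setminus\{1\}$ and $h\in H$. Both $X$ and $hX$ lie in $\Lambda(H)$, which is disjoint from $\mathcal O$. By (6.2), $\gamma X\subset\mathcal O$, so $\gamma X\cap X=\emptyset$.

**Property 4.** Take a continuous $\Gamma$-equivariant map $\mathbb H^2\to\mathbb H^n$; it is proper. The closures of the images of the complements of large discs are nested continua with intersection $\Lambda(\Gamma)$. So $\Lambda(\Gamma)$ is connected.

Let $T$ be the boundary of $C_{3/4}$ in $\mathbb R^m$, so that $g_0(T)\subset\mathcal A$.

*Claim: the set $T\cap g_0^{-1}\Lambda(\Gamma)$ is bounded.*

For the proof, change coordinates so that $g_0$ is the identity. Suppose that points $x_i\in T\cap\Lambda(\Gamma)$ tend to $\infty$. They lie in $\mathcal A\subset\Omega(H)$, so by (6.3) they lie in $\mathcal O$. After passing to a subsequence, there are $h_i\in H$ with
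$$h_ix_i\to y\in O_0\cup\dots\cup O_{L-1}\subset\Omega(H).$$

We may assume that the open balls of radius $1/4$ about the $x_i$ are disjoint. They lie in $\mathcal A$. By Lemma 5.1, their images under the respective $h_i$ are pairwise disjoint round balls. These images therefore shrink to $y$.

Choose integers $l_i$ so that, along a further subsequence, $t^{-l_i}x_i$ converges in $\mathbb R^m$. Then the Möbius maps $h_it^{l_i}$ converge to the constant $y$ on a fixed open ball. By the convergence property of Möbius maps, a subsequence converges to $y$ off a single point. But (D2) gives
$$h_it^{l_i}\Lambda(D)=h_i\Lambda(D)\subset\Lambda(H).$$
So $y\in\Lambda(H)$, a contradiction. This proves the claim.

Return to the coordinates of §4. Fix $v\in K$, and take $a$ and a subsequence as in (H3). Put $z=-ae+v$, and let $\mathcal N$ be the intersection of $\Lambda(\Gamma)$ with the open ball of radius $1/2$ about $z$.

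The open horns $V_k=\gamma_k^{-1}g_0(C_{3/4})$ are pairwise disjoint. By the claim, $\partial V_k\cap\Lambda(\Gamma)$ consists of the tip $\phi_k(\infty)$ and the image under $\gamma_k^{-1}g_0$ of a fixed bounded set. By (H3), the tips tend to $\infty$ and these images shrink to $-ae$. So for large $k$ in the subsequence, $V_k\cap\mathcal N$ is both open and closed in $\mathcal N$.

By Lemma 5.2 there are points $z_k\in V_k\cap\Lambda(\Gamma)$ with $z_k\to z$. In particular $z\in\Lambda(\Gamma)$. The point $z$ lies in at most one $V_k$. Hence, for large $k$, the points $z_k$ and $z$ lie in different components of $\mathcal N$. So $\Lambda(\Gamma)$ is not locally connected at $z$.

**Property 5.** Suppose $f\colon\partial\Gamma\to\partial\mathbb H^n$ is continuous and equivariant. Fixed points of nontrivial elements are dense in $\partial\Gamma$, and $f$ sends them to fixed points of loxodromics. So the image of $f$ is a nonempty closed invariant subset of $\Lambda(\Gamma)$, and therefore equals $\Lambda(\Gamma)$. A Hausdorff continuous image of the circle $\partial\Gamma$ is locally connected. This contradicts property 4. ∎
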